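\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ba}{\mathbf a}
\newcommand{\bA}{\mathbf A}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent{\it Proof} - }
\newcommand{\bbox}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Regularity of Lipschitz Free Boundaries in Degenerate\\ and Singular Two-Phase Stefan Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

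\begin{abstract}
We consider the two-phase Stefan problem governed by the parabolic $p$--Laplacian, for $p>\frac{2N}{N+2}$. We prove that a Lipschitz free boundary along which the temperature is non-degenerate is $C^{1,\al}$ in space and time, and that the solution is classical. If in each phase the temperature either has a strict sign or vanishes identically, the free boundary is $C^\infty$. When the spatial Lipschitz constant is small, non-degeneracy follows from a growth condition at a single point, which for $p\le2$ is a consequence of strict positivity in one phase.
\vskip.2truecm\noindent\textbf{AMS Subject Classification (2020):} Primary 35R35, 80A22; Secondary 35K65, 35K67, 35B65
\vskip.2truecm\noindent\textbf{Key Words:} Stefan problem, Degenerate and Singular Parabolic Equations, Free boundary regularity, Boundary Harnack inequality.
\end{abstract}

\section{Introduction}
The subject of this paper is the interface in the two-phase Stefan problem
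\begin{equation}\label{eq}
(u+\chi)_t-\dvg\ba(Du)=0,\qquad \ba(\xi)=|\xi|^{p-2}\xi .
\end{equation}
Here $u$ is the temperature, $Du$ its spatial gradient, and $\chi$ the characteristic function of the liquid region. Throughout, $N\ge2$ and $p>\frac{2N}{N+2}$. This covers the degenerate range, the singular super-critical range, and part of the sub-critical one.

Write $x=(x',x_N)$, and let $f:\rr^{N-1}\times\rr\to\rr$ satisfy
\[
f(0,0)=0,\qquad |f(x',t)-f(y',s)|\le L|x'-y'|+L_*|t-s|,\qquad L\ge1 .
\]
Let $\Gamma$ be the graph $\{x_N=f\}$, let $E^\pm=\{\pm(x_N-f)>0\}$, and let $\chi$ be the characteristic function of $E^+$. Time sections are denoted by $\Gamma_t$, $E^\pm_t$. A \emph{solution with Lipschitz free boundary} $\Gamma$ is a continuous function $u$, defined in a neighbourhood of the origin of $\rr^{N+1}$, such that $Du\in L^p_{\rm loc}$, $\pm u\ge0$ in $E^\pm$, and \eqref{eq} holds in the sense of distributions. One-phase solutions are included. Formally, \eqref{eq} consists of the equation $u_t=\Delta_pu$ in $E^\pm$ and the Stefan condition
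\begin{equation}\label{stefan}
-\frac{f_t}{\sqrt{1+|D'f|^2}}=|Du^+|^{p-1}-|Du^-|^{p-1}\qquad\text{on }\Gamma,
\end{equation}
where $Du^\pm$ are the limits of $Du$ from $E^\pm$.

Balls of $\rr^N$ and $\rr^{N-1}$ are denoted by $B_r$ and $B_r'$, and $s_\pm=\max\{\pm s,0\}$. Unless otherwise stated, the positive constants $\gm,c,\al$ depend only on $N,p,L$, and $A\approx B$ means $cB\le A\le\gm B$. Constants $C$, and the meaning of ``small $r$'', may also depend on $u$ and $L_*$.

The problem is to decide whether a Lipschitz interface is smooth. For stationary two-phase problems this was done by Caffarelli \cite{C} for the Laplacian, and by Lewis and Nystr\"om \cite{LN2} for the $p$--Laplacian. For the Stefan problem with $p=2$, Athanasopoulos, Caffarelli and Salsa proved that $u$ is Lipschitz \cite{ACS1}, that corners may persist, and that $\Gamma$ is $C^1$ under a non-degeneracy condition \cite{ACS2} or a flatness condition \cite{ACS3}. Koch \cite{Ko} showed that classical solutions are smooth. A perturbative approach, again for linear diffusion, is developed in \cite{DFS,FGJ}.

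For $p\ne2$ there are continuity estimates for the temperature (see \cite{BKU}). Avelin, Gianazza and Salsa \cite{AGS} proved Carleson estimates in Lipschitz cylinders, and presented them as a first step towards the regularity of Lipschitz or flat free boundaries. Boundary Harnack inequalities in $C^{1,1}$ cylinders are found in \cite{AGS,AKN}. As far as we know, the free boundary question has remained open. Theorems~\ref{T1} and \ref{T2} answer it for Lipschitz graphs.

Three obstacles separate this problem from the case $p=2$. The Alt--Caffarelli--Friedman formula, which gives the Lipschitz bound in \cite{ACS1}, is not available. Multiples of solutions are not solutions. Finally, for $p>2$ the boundary Harnack inequality fails even in a half-space \cite{AGS}, and non-degeneracy of one phase gives no information on the other.

We first show that in a ball of radius $r$ each phase is a multiple of a $p$--harmonic function, up to an \emph{additive} error $r^{1+\theta}$. This remains true when the boundary Harnack inequality fails. As a consequence, between the scales $r^{1+\eta}$ and $r$ the interface is an approximate Hele-Shaw flow, a point of view used for $p=2$ in \cite{CK}. For such flows we enlarge the cone of monotonicity at a geometric rate. The cones and the convolutions of variable radius are Caffarelli's \cite{C}, as adapted to the $p$--Laplacian in \cite{LN2}. The idea of accumulating the gain over a set of times is Silvestre's \cite{Si}. The Lipschitz bound comes from the same mechanism: where the slope is large, $u$ is almost $p$--harmonic across $\Gamma$ (compare \cite{DS}), so $\Gamma$ is flat and the slope stops growing.

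\section{Lipschitz Free Boundaries}
\subsection{Main Results}

\begin{theorem}\label{T1}
\emph{(Lipschitz Free Boundaries are Smooth)} Let $u$ be a solution with Lipschitz free boundary $\Gamma$. Assume that for some $m_o,r_o>0$
\begin{equation}\label{nd}
\sup_{B_r(x)}|u(\cdot,t)|\ge m_or\qquad\text{for all $r<r_o$ and all $(x,t)\in\Gamma$ near the origin.}
\end{equation}
Then the following holds in a neighbourhood of the origin.
\begin{description}
\item[(a)] The derivatives $D'f$ and $f_t$ are H\"older continuous, $Du$ is H\"older continuous up to $\Gamma$ from each side, and \eqref{stefan} holds at every point.
\item[(b)] Suppose that in each of $E^+$, $E^-$ the function $u$ is either nowhere zero or identically zero. Then $f\in C^\infty$, and $u$ is $C^\infty$ up to $\Gamma$ from each side.
\end{description}
\end{theorem}

There is no restriction on $L$ and $L_*$, and no gradient bound is assumed. The phase responsible for \eqref{nd} may change with the point and with the radius.

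\begin{theorem}\label{T2}
\emph{(Flat Graphs)} There are $L_o,\eta_o>0$, depending only on $N,p$, with the following property. Let $u$ be a solution with Lipschitz free boundary, with $\|D'f\|_\infty\le L_o$ and
\begin{equation}\label{growth}
\limsup_{r\to0}\ r^{-1-\eta_o}\sup_{B_r}|u(\cdot,0)|>0 .
\end{equation}
Then \eqref{nd} holds, and so do the conclusions of Theorem~\ref{T1}. If $p\le2$ and $\|D'f\|_\infty\le L_o$, condition \eqref{growth} is satisfied whenever $u$ is nowhere zero in one of the two phases.
\end{theorem}

\begin{remark}{\normalfont
Flatness here means a small spatial Lipschitz constant. We do not treat interfaces that are only close to a hyperplane in the Hausdorff distance.}
\end{remark}

\subsection{A Counterexample}
When $p>2$, positivity cannot replace \eqref{growth}. Let $E$ be any time-independent Lipschitz epigraph with $0\in\partial E$. Let $u$ solve $u_t=\Delta_pu$ in $(E\cap B_2)\times(-1,1)$, with data $\eps\dist(x,\partial E)^{p/(p-2)}$ on the parabolic boundary. Then $u>0$. For small $\eps$, compare $u$ with the explicit solutions $c(2-t)^{-1/(p-2)}|x-z|^{p/(p-2)}$, $z\in\partial E$. This gives $u\le C\dist(x,\partial E)^{p/(p-2)}$, so $Du$ vanishes on $\partial E$. The extension of $u$ by zero therefore solves \eqref{eq}, and its free boundary is $\partial E$ at all times.

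\subsection{The Elliptic Boundary Harnack Inequality}
In the rest of this section $g$ has Lipschitz constant at most $L$, $E=\{x_N>g(x')\}$, and $d=x_N-g(x')$. By reflection, everything applies below the graph as well. The following theorem is proved in \cite{LN1}; see also \cite[\S~2]{LN2}.

\begin{theorem}\label{LN}
Let $x_o\in\partial E$. Let $V,W$ be positive and $p$--harmonic in $E\cap B_r(x_o)$, and vanish continuously on $\partial E\cap B_r(x_o)$. Then in $E\cap B_{r/\gm}(x_o)$
\begin{gather}
\Big|\log\frac VW(x)-\log\frac VW(y)\Big|\le\gm\Big(\frac{|x-y|}r\Big)^\al,\label{ratio}\\
cW/d\le\partial_NW\le|DW|\le\gm W/d .\label{grad}
\end{gather}
\end{theorem}

Let $\mathcal H(E)$ be the class of positive $p$--harmonic functions in $E$ that vanish continuously on $\partial E$, extended by zero. It is not empty, by exhaustion. Letting $r\to\infty$ in \eqref{ratio} shows that its elements are multiples of one another.

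Let $W\in\mathcal H(E)$. By \eqref{grad}, $W$ is smooth in $E$ and $|D^2W|\le\gm W/d^2$. By \eqref{grad} in rotated coordinates, $W$ is non-decreasing in every direction $\xi$ with $\xi_N\ge L|\xi'|$. For $x_o\in\partial E$ define the slope $\sig(x_o,r)=W(x_o+re_N)/r$. Integrating \eqref{grad}, we see that $W(x_o+re_N)$ grows between two positive powers of $r$. Hence
\[
\sup_{B_r(x_o)}W\approx r\sig(x_o,r),\qquad \sig(x_o,r)\approx\sig(x_1,r_1)\ \text{ if } r_1\approx r,\ |x_1-x_o|\le\gm r .
\]
Let $B\subset B_{\gm r}(x_o)$ be a ball of radius $\approx r$. Radial barriers give, in $B_{\gm r}(x_o)$,
\begin{equation}\label{balls}
\begin{aligned}
W&\le\gm\,\sig(x_o,r)\dist(\cdot,B)&&\text{if }B\cap E=\emptyset,\\
W&\ge c\,\sig(x_o,r)\dist(\cdot,\rr^N\setminus B)&&\text{if }B\subset E .
\end{aligned}
\end{equation}

\begin{lemma}\label{hopf}
Given $R\ge2$ and $\ka>0$, there are $R'=R'(R,L)$ and $c=c(N,p,L,R,\ka)$ with the following property. Let $|g(0)|\le1$, $W\in\mathcal H(E)$, and let $V$ be a multiple of a translate of $W$, with $V\ge W$ in $B_{R'}$. Suppose $V\ge(1+s)W$ at some point of $B_R\cap\{d\ge\ka\}$, where $0<s\le1$. Then $V\ge(1+cs)W$ in $B_R$.
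\end{lemma}
\pf By \eqref{grad}, $|DV|+|DW|$ is comparable to a constant on each Whitney ball of $E\cap B_{R'}$. Thus $V-W$ solves a linear uniformly elliptic equation there, and Harnack's inequality gives
\begin{equation}\label{hopf1}
V\ge(1+c(\ka')s)W\quad\text{in }\bar B_{R+1}\cap\{d\ge\ka'\},\qquad\text{for every }\ka'>0 .
\end{equation}
Normalize $W(2e_N)=1$ and choose $\mu\in(0,1)$ with $W^\mu\ge cd$ in $B_{R+1}$. Fix $\bar x\in E\cap B_R$ and set $\phi=W^\mu+\eps(1-2|x-\bar x|^2)$. Let $\mathcal L$ be the linearization of $\Delta_p$ at $W$. Then $\mathcal LW=0$ and, for small $\eps$,
\[
\mathcal L(W\phi)=(p-1)\mu(1+\mu)W^{\mu-1}|DW|^p+O(\eps|DW|^{p-1})\ge cW^{\mu-1}|DW|^p .
\]
Consider $Z=W(1+s'\phi)$. For any point $y$, $Z$ is a multiple of $W+s''W(\phi-\phi(y))$ with $s''\approx s'$. At $y$, the first and second derivatives of $W(\phi-\phi(y))$ are $O(W^{1+\mu}/d)$ and $O(W^{1+\mu}/d^2)$. The error made in linearizing $\Delta_p$ is then $O(s'^2W^{2\mu-1}|DW|^p)$. Hence $Z$ is $p$--subharmonic in $E\cap B_1(\bar x)$ for $s'\le c$.

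On $\partial B_1(\bar x)$, either $\phi\le0$, or $W^\mu\ge\eps$ and \eqref{hopf1} applies. So $Z\le V$ for $s'=cs$, by comparison. Since $\phi(\bar x)\ge\eps$, the lemma follows.\bbox

\subsection{Barriers}
The first barrier is the one of \cite{C,LN2}.

\begin{lemma}\label{conv}
Let $0<r_1<r_2$ and $P\in\rr^N$. There are $c=c(N,p,r_1,r_2)$ and $\psi\in C^2(\rr^N;[0,1])$, positive exactly in $B_{r_2}(P)$, such that the following holds. Let $\vp=\eps(\mu_o+\mu\psi)$, with $0<\eps\le1$, $\frac12\le\mu_o\le1$, $0\le\mu\le c$, and let $W\in\mathcal H(E)$. Then the functions
\[
y\mapsto\max_{|x-y|\le\vp(y)}W(x),\qquad y\mapsto\min_{|x-y|\le\vp(y)}W(x)
\]
are respectively $p$--subharmonic and $p$--superharmonic outside $\bar B_{r_1}(P)$, wherever they are positive.
\end{lemma}
\pf Outside $B_{r_1}(P)$ let $\psi$ be a multiple of $(|y-P|^{-k}-r_2^{-k})_+^3$, with $k$ large. There $\operatorname{tr}(BD^2\psi)\ge c|D\psi|^2$ for all $B=I+(p-2)e\otimes e$, $|e|=1$.

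Let the maximum at $y_o$ be attained at $y_o+\vp(y_o)\nu$, so that $DW=|DW|\nu\ne0$ at that point. Set $\lambda=|\nu+D\vp(y_o)|$. Choose a rotation $O$ with $O(\nu+D\vp(y_o))=\lambda\nu$ and $|O-I|\le\gm|D\vp(y_o)|$. The matrix $J=(\lambda O-I-\nu\otimes D\vp)/\vp$, evaluated at $y_o$, satisfies $\nu^TJ=0$. Put
\[
Y(y)=y+\vp(y)\frac{\nu+J(y-y_o)}{|\nu+J(y-y_o)|}.
\]
Then $W\circ Y$ touches the maximum function from below at $y_o$, and $DY(y_o)=\lambda O$. Since $\Delta_p$ is invariant under similarities, $\Delta_p(W\circ Y)(y_o)$ is a positive multiple of $\operatorname{tr}\big(B(D^2\vp-\vp J^TJ)\big)$, for some $B$ as above. This is at least $\eps\mu(c-\gm\mu)|D\psi|^2\ge0$. So the maximum function is a viscosity subsolution, hence $p$--subharmonic \cite{JLM}. For the minimum, use $-W$.\bbox

The second barrier is radial. Let $|\nu|=1$, $\ell>0$, let $\ka$ be small, $\mathsf R=\ell/(64\ka)$, and $|\varsigma|\le\ka\ell$. Set
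\[
Z_\varsigma(x)=\int_{\mathsf R+\varsigma}^{|x+\mathsf R\nu|}(\mathsf R/s)^{\frac{N-1}{p-1}}ds .
\]
In $B_\ell$ this function is $p$--harmonic, $|DZ_\varsigma|=1+O(\ka)$, and $Z_\varsigma=(1+O(\ka))(|x+\mathsf R\nu|-\mathsf R-\varsigma)$. Moreover, for $\ell/2\le|x|\le\ell$,
\begin{equation}\label{shell}
(\nu\cdot x+\ka\ell)_+\le(1+\gm\ka)(Z_\varsigma)_+,\qquad(\nu\cdot x+\ka\ell)_-\ge(1-\gm\ka)(Z_\varsigma)_- .
\end{equation}
Indeed, $|x+\mathsf R\nu|-\mathsf R$ is at least $\nu\cdot x+4\ka\ell$ if $|\nu\cdot x|\le\ell/4$, and equals $(1+O(\ka))\nu\cdot x$ otherwise.

\begin{lemma}\label{dini}
Let $g(0)=0$, $W\in\mathcal H(E)$, $\rho_i=2^{-i}r$, and $\be_i=\rho_i^{-1}\min_b\max_{|y|\le\rho_i}|g(y)-b\cdot y|$. If $\be_0,\dots,\be_j\le c$, then
\[
\Big|\log\frac{\sig(0,\rho_j)}{\sig(0,r)}\Big|\le\gm\Big(1+\sum_{i=0}^j\be_i\Big).
\]
\end{lemma}
\pf Let $\nu_i$ be the upward normal of an optimal plane. Then $\be_{i+1}+|\nu_{i+1}-\nu_i|\le\gm\be_i$. Let $A_i',A_i$ be the best constants in
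\[
A_i'(\nu_i\cdot x-\be_i\rho_i)_+\le W\le A_i(\nu_i\cdot x+\be_i\rho_i)_+\qquad\text{in }B_{\rho_{i+1}}.
\]
By \eqref{balls}, $A_0\le\gm\sig(0,r)$ and $A_0'\ge c\sig(0,r)$. Also $cA_j'\le\sig(0,\rho_j)\le\gm A_j$.

Put $s=\nu_{i+1}\cdot x+\be_{i+1}\rho_{i+1}$ and $\ell=\rho_{i+3}$. In $B_{\rho_{i+1}}$ we have $W\le A_i(s+\gm\be_i\ell)_+$, and $W=0$ where $s\le0$. Let $x\in B_{\rho_{i+2}}$ with $0<s(x)<\ell$. Compare $W$ with $A_i(1+\gm\ka)Z_0$, where $\ka=\gm\be_i$, in the half-ball of radius $\ell$ centered at the projection of $x$ on $\{s=0\}$. By \eqref{shell} we get $W(x)\le(1+\gm\be_i)A_is(x)$. This bound is immediate if $s(x)\ge\ell$. Thus $A_{i+1}\le(1+\gm\be_i)A_i$. The second inequality in \eqref{shell}, with $-\nu_{i+1}$, gives $A'_{i+1}\ge(1-\gm\be_i)A_i'$ in the same way.\bbox

\begin{lemma}\label{sandwich}
There is $\al=\al(N,p)\in(0,1)$ with the following property. Let $\ka$ be small, $\ell=\ka^{1/\al}\bar\ell$, and $s=\nu\cdot x$. Let $0\le V_0\le V_1$ be continuous in $\bar B_{\bar\ell}$ and $p$--harmonic where positive. Suppose $V_0\le\gm A(s+\ka\ell)_+$ and $V_1\ge cA(s-\ka\ell)_+$, with $A>0$. Then for some $A'\approx A$
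\[
V_0\le A'(s+\gm\ka\ell)_+,\qquad V_1\ge A'(s-\gm\ka\ell)_+\qquad\text{in }B_\ell .
\]
\end{lemma}
\pf Let $Z$ be $p$--harmonic in $B_{\bar\ell}\cap\{s>\ka\ell\}$, with boundary values $(V_0-2\gm A\ka\ell)_+$. These vanish on the flat part, and $V_0-2\gm A\ka\ell\le Z\le V_1$. Odd reflection and the interior $C^{1,\al}$ estimate give $A''\in[0,\gm A]$ with $|Z-A''(s-\ka\ell)|\le\gm A\ell(\ell/\bar\ell)^\al=\gm A\ka\ell$ in $B_\ell\cap\{s>\ka\ell\}$. Take $A'=\max\{A'',cA\}$.\bbox

\section{Boundary Estimates for the Temperature}
\subsection{Comparison with $p$--Harmonic Functions}
There are functions $H^\pm(\cdot,t)\in\mathcal H(E_t^\pm)$ such that
\begin{equation}\label{Ht}
H^\pm(x,t)\le H^\pm(x\pm L_*|t-s|e_N,s)\qquad\text{for all }x,t,s .
\end{equation}
To see this, let $W\in\mathcal H(E_s^+)$. Solving Dirichlet problems in large subdomains of $E_t^+$, we find an element of $\mathcal H(E_t^+)$ between the two translates $W(\cdot\mp L_*|t-s|e_N)$. By \eqref{grad}, its ratio to $W$ tends to $1$ along the positive $x_N$--axis. Hence \eqref{Ht} holds if we normalize $H^+(Re_N,t)/H^+(Re_N,0)\to1$ as $R\to\infty$. The function $H^-$ is obtained likewise.

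For $X=(x',t)$ and $x=(x',f(X))$, set
\begin{gather*}
S^\pm(X,r)=\frac{|u(x\pm re_N,t)|}r,\qquad\sig^\pm(X,r)=\frac{H^\pm(x\pm re_N,t)}r,\qquad a^\pm=\frac{S^\pm}{\sig^\pm},\\
S=S^++S^-,\qquad\be(X,r)=\frac1r\min_b\max_{|y|\le r}|f(x'+y,t)-f(x',t)-b\cdot y| .
\end{gather*}
From now on all points lie in a small fixed neighbourhood of the origin. The next result needs no non-degeneracy.

\begin{theorem}\label{approx}
There is $\theta=\theta(N,p,L)\in(0,1)$ with the following property. Let $M\ge1$, $(x_o,t_o)\in\Gamma$, let $r$ be small, and put $U=a^+H^+(\cdot,t_o)-a^-H^-(\cdot,t_o)$, where $a^\pm=a^\pm(x_o',t_o,r)$. If $|t-t_o|\le r^{2-\theta}$, then
\[
\sup_{B_{Mr}(x_o)}|u(\cdot,t)-U|\le Cr^{1+\theta},\qquad\int_{B_{Mr}(x_o)}|\ba(Du(\cdot,t))-\ba(DU)|\,dx\le Cr^{N+\theta},
\]
with $C$ depending also on $M$.
\end{theorem}
In particular $\sup_{B_r(x)}|u(\cdot,t)|\le\gm rS(X,r)+Cr^{1+\theta}$, and
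\begin{equation}\label{one}
|S^\pm(y',t,\rho)-a^\pm(x',t,r)\sig^\pm(y',t,\rho)|\le Cr^{1+\theta}/\rho\qquad\text{if }|y'-x'|\le2r,\ \rho\le r .
\end{equation}
Summing over the scales $r_i=2^{-i}r$,
\begin{equation}\label{chain}
|a^\pm(X,\rho)-a^\pm(X,r)|\le C\sum_{\rho\le r_i\le r}\frac{r_i^\theta}{\sig^\pm(X,r_i)} .
\end{equation}

\subsection{H\"older Continuity in Time}
Let $d=|x_N-f(x',t)|$, and let $\eta>0$ be arbitrarily small; $C$ may depend on $\eta$. Since $\chi_t=-\partial_N(f_t\chi)$, we have $u_t-\Delta_pu=\dvg F$ with $F$ bounded. By \cite{AM}, $Du\in L^q_{\rm loc}$ for all $q<\infty$. The parabolic Poincar\'e inequality bounds the mean oscillation of $u$ on $B_r\times(t-r^2,t)$ by $\gm r$ times the mean of $|Du|+|Du|^{p-1}+|F|$. Campanato's theorem then gives
\begin{equation}\label{almost}
|u(x,t)-u(y,s)|\le C(|x-y|+|t-s|^{1/2})^{1-\eta},\qquad|u|\le Cd^{1-\eta}.
\end{equation}
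Solutions of $u_t=\Delta_pu$ that are bounded by $1$ in a unit cylinder satisfy a universal interior H\"older estimate for $Du$ \cite[Chapters VIII--IX]{DB}. Mollifying in space at scale $\sqrt s$, one deduces that their time increments are $O(s^{1/2+\al})$. We apply this in intrinsic cylinders of radius $cd$ and height $d^{2+\eta(p-2)}$, which do not meet $\Gamma$. This gives
\begin{equation}\label{int}
\begin{gathered}
|Du|+d^\al[Du(\cdot,t)]_{C^\al(B_{cd}(x))}\le Cd^{-\eta},\\
|u(x,t+s)-u(x,t)|\le Cd^{-2\al-\gm\eta}s^{1/2+\al}\qquad\text{for }0<s\le cd^{2+\gm\eta}.
\end{gathered}
\end{equation}

\begin{lemma}\label{time}
For some $\theta_1\in(0,\frac14)$, depending only on $N,p$, we have $|u(x,t+s)-u(x,t)|\le C|s|^{1/2+\theta_1}$.
\end{lemma}
\pf Let $s>0$ be small, and let $w=\pm(u(x,t+s)-u(x,t))$. Fix a small $\mu$, and put $\varrho=s^{1/2-\mu}$, $l=s^{1/2+\al\mu}$. Take $\eta\ll\mu$. Then $w<l$ for $d\ge\varrho$ by \eqref{int}, and for $d\le s^{3/4}$ by \eqref{almost}. In the remaining strip both $u$ and its time translate solve the homogeneous equation. There their gradients are at most $Cs^{-\eta}$, and $|w|\le Cs^{1/2-\eta}$.

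Let $k=4N+8$ and $q=\max\{p,2\}$. Fix cylinders $Q_k\Subset\dots\Subset Q_0$ about the origin, and set $w_j=(w-l-jl/k)_+$ and $A_j=Q_j\cap\{w_j>0\}$. Test the difference of the equations with $w_j\zeta$, where $\zeta$ is a cutoff in $Q_j$ equal to $1$ near $\bar Q_{j+1}$. By the monotonicity of $\ba$ and the gradient bound,
\[
\iint_{\{\zeta=1\}}|Dw_j|^q\le Cs^{1/2-\gm\eta}|A_j| .
\]
Poincar\'e's inequality on vertical segments of length $\varrho$ yields
\[
|A_{j+1}|\le C(\varrho/l)^qs^{1/2-\gm\eta}|A_j|\le s^{1/4}|A_j|,
\]
provided $\mu$ is small. Thus $|A_k|\le Cs^{N+2}$. If $w>3l$ at a point well inside $Q_k$, then \eqref{almost} would give $|A_k|\ge s^{N+1}/C$, which is impossible for small $s$.\bbox

\subsection{Proof of Theorem~\ref{approx}}
We treat the positive phase. The exponents $\theta_i>0$ below depend only on $N,p,L$, and $\eta$ is chosen last. For small $R$, let $V$ be $p$--harmonic in
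\[
G=\{|x'-x_o'|<R,\ 0<x_N-f(x',t_o)<R\},
\]
with boundary values $u(\cdot,t_o)$. By minimality and the standard global H\"older estimate,
\[
\int_G|DV|^p\le CR^{N-\eta p},\qquad|V(x)-V(y)|\le CR^{1-\eta}(|x-y|/R)^\al .
\]
Let $J=[t_o,t_o+R^{2-\theta_1}]$. By Lemma~\ref{time}, $u$ varies by at most $CR^{1+\theta_1}$ over $J$, while $\Gamma_t$ moves by at most $CR^{2-\theta_1}$. Hence, for small $\theta_2$, the function $v=(|u-V|-R^{1+\theta_2})_+$ on $\bar G\times J$ vanishes near $\partial G\times J$ and near $\overline{E^-}$. Testing with $v\operatorname{sign}(u-V)$,
\[
\iint_{\{v>0\}}(\ba(Du)-\ba(DV))\cdot(Du-DV)\le\int_Gv^2(\cdot,t_o)\le CR^{N+2-2\eta}.
\]
At some $t\in J$ the spatial integral on the left is at most $CR^{N+\theta_1-2\eta}$. H\"older's inequality gives $\int_G|Dv|\le CR^{N+\theta_3}$ at that time, and so $\int_Gv\le CR^{N+1+\theta_3}$. Interpolating with the H\"older bounds and returning to time $t_o$, we obtain
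\[
|u(\cdot,t_o)-V|\le CR^{1+\theta_4}\quad\text{in }G,\qquad\theta_4\le\tfrac12 .
\]
Choose $R=r^{1-\theta_4/2}$, so that $R^{1+\theta_4}\le r^{1+\theta_4/4}$. By \eqref{ratio}, there is $a\ge0$ with $|V-aH^+(\cdot,t_o)|\le C(r/R)^\al r^{1-\eta}$ in $G\cap B_{2Mr}(x_o)$. Evaluating at $x_o+re_N$ allows us to replace $a$ by $a^+$. Together with Lemma~\ref{time}, this proves the first estimate in $B_{2Mr}(x_o)$, with an exponent $\theta_5$.

Where $d\ge r^{1+\theta_5/2}$ we have $|u-U|\le Cr^{\theta_5/2}d$, and $U$ also satisfies the first line of \eqref{int}. By interpolation, $|Du-DU|\le Cr^{\theta_6}$ there. The remaining strip has measure at most $Cr^{N+\theta_5/2}$, and $\int_{B_{Mr}(x_o)}(|Du|^p+|DU|^p)\le Cr^{N-\eta p}$. H\"older's inequality gives the second estimate.\bbox

\section{Enlargement of the Cone of Monotonicity}
\subsection{Decay of the Flatness}

\begin{theorem}\label{decay}
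There is $\eta_1=\eta_1(N,p,L)\in(0,\frac\theta{4p})$, and for each $\Lambda\ge1$ there are $\gm_1,\al_1>0$ depending only on $N,p,L,\Lambda$, such that the following holds for small $r$. Let $r^{\eta_1}\le q\le1$. Let $I$ be an interval with right endpoint $t_o$, such that
\[
\int_IS(x_o',t,r)^{p-1}dt=r,\qquad S(x_o',t,r)\ge r^{\eta_1}\ \text{ on }I .
\]
Assume that
\[
\Lambda^{-1}\le\frac{S(x',t,\rho)}{S(x_o',t,r)}\le\Lambda\qquad\text{for }|x'-x_o'|\le r,\ t\in I,\ q^2r\le\rho\le r .
\]
Then $\be(x_o',t_o,qr)\le\gm_1q^{\al_1}$.
\end{theorem}

\subsection{Intrinsic Rescaling}
Let $x_o=(x_o',f(x_o',t_o))$, and change variables by
\[
x\to\frac{x-x_o}r,\qquad t\to\frac1r\int_{t_o}^tS(x_o',s,r)^{p-1}ds .
\]
Divide $H^\pm$ by $r$, set $a^\pm(t)=a^\pm(x_o',t,r)/S(x_o',t,r)$, and keep the same names for all objects. Let $k_t^\pm(\psi)=-\int\ba(DH^\pm)\cdot D\psi\,dx$ be the Riesz measures of $H^\pm(\cdot,t)$, which are supported on $\Gamma_t$. Put $\dl=r^{2p\eta_1}\le q^2$. For $t\in[-1,0]$ we have:
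\begin{description}
\item[(A1)] $f(0,0)=0$, $|D'f|\le L$, $|f_t|\le1/\dl$, and \eqref{Ht} holds with $1/\dl$ in place of $L_*$.
\item[(A2)] $\frac1{2\Lambda}\le a^+(t)\sig^+(x',t,\rho)+a^-(t)\sig^-(x',t,\rho)\le2\Lambda$ for $|x'|\le1$, $q^2\le\rho\le1$.
\item[(A3)] For Lipschitz $\psi(x,t)$ supported in $\{|x'|\le1\}$, and $[t_1,t_2]\subset[-1,0]$,
\[
\Big|\int_{t_1}^{t_2}\!\Big[\int f_t\,\psi(x',f,t)\,dx'+(a^+)^{p-1}k_t^+(\psi)-(a^-)^{p-1}k_t^-(\psi)\Big]dt\Big|\le r^{\theta/2}\|\psi\|_{W^{1,\infty}}.
\]
\end{description}
Property (A1) is clear, and (A2) follows from \eqref{one}. For (A3), test \eqref{eq} with $\psi(x',f,t)\zeta(x_N-f)$, written in the old variables, where $\zeta$ is a cutoff with $\zeta(0)=1$. We have $|I|\le r^{1-p\eta_1}$. So, for $\psi$ of norm one, the terms containing $u$ are at most $Cr^{N+1-\eta-p\eta_1}$. By Theorem~\ref{approx}, replacing $Du$ with $DU$ at each time costs $Cr^{N+\theta-p\eta_1}$. Dividing by $r^N$ gives (A3).

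By taking $\eta_1$ small, we can make $r^{\theta/2}$ smaller than any prescribed power of $\dl$. The power we need will depend only on $N,p$.

Let $M=M(L)$ be large and $T=T(N,p,L,\Lambda)$ small, both to be chosen. Set $\mathcal K=\{\xi_N\ge b\cdot\xi'+\om|\xi'|\}$. We say that $\mathcal C(\rho,h,b,\om)$ holds if
\begin{equation}\label{mono}
H^+(x+\xi,t)\ge e^{g}H^+(x,t),\qquad H^-(x,t)\ge e^{g}H^-(x+\xi,t),
\end{equation}
with $g=-T\om|\xi'|/\rho$, whenever $t\in[-T\rho,0]$, $x,x+\xi\in B_{M\rho}$, $\xi\in\mathcal K$, and $|\xi'|\ge h$.

\begin{lemma}\label{step}
There are $\vartheta,c_1,h_o\in(0,1)$, depending only on $N,p,L,\Lambda$, with the following property. Let $\dl$ be small, $\rho\le1/M$, $q^2\le h_oh\le h_o^2\rho$, and $\dl\le\om\le L$. Then $\mathcal C(\rho,h,b,\om)$ implies $\mathcal C(\vartheta\rho,2h,b',(1-c_1)\om)$ for some $b'$.
\end{lemma}

Theorem~\ref{decay} follows by iteration. Since $\be\le L$, we may assume that $q$ is small. The property $\mathcal C(1/M,q^{3/2},0,L)$ holds by the monotonicity of $H^\pm$. Apply the lemma $k=\lfloor c\log(1/q)\rfloor$ times, with $c$ so small that $\vartheta^k/M\ge q^{1/2}$, $2^kq^{3/2}\le q$ and $(1-c_1)^k\ge q$. Estimate \eqref{coarse} below then gives $\be(0,0,q)\le3L(1-c_1)^k$.

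\subsection{Proof of Lemma~\ref{step}}
Dilating space and time by the same factor, we assume $\rho=1$. This multiplies the error in (A3) by at most $\dl^{-N-1}$. In this subsection $\gm,c$ may depend on $\Lambda$, but not on $T$ or $h_o$. Let $\al$ be as in Lemma~\ref{sandwich}, and fix
\[
\ka=\dl^3,\qquad\bar\ell=\dl^2\ka^{1+1/\al},\qquad\ell=\ka^{1/\al}\bar\ell,\qquad\tfrac12\dl\bar\ell^2\le\Delta\le\dl\bar\ell^2,
\]
with $T/\Delta$ an even integer. Set $t_i=-T+i\Delta$. In one time step $\Gamma_t$ moves by at most $\bar\ell^2$.

Apply (A3) to a bump function of $x'$ with a small fixed radius, and use (A2) and Caccioppoli's inequality. This shows that $|f(0,t)|\le1$ on $[-T,0]$ if $T$ is small. Next, \eqref{mono} implies $f(x'+\xi',t)\le f(x',t)+b\cdot\xi'+\om|\xi'|$ for $|\xi'|\ge h$, as long as both points lie in $B_4'$. Hence $|b|\le2L$ and
\begin{equation}\label{coarse}
|f(x',t)-f(y',t)-b\cdot(x'-y')|\le\om(|x'-y'|+2h)\qquad\text{in }B_3' .
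\end{equation}
Fix a smooth probability density $\zeta$ supported in $B_1'$, and set $\bar b(t)=\int\zeta D'f\,dx'$. By \eqref{coarse}, $|\bar b(t)-b|\le\gm\om$.

Choose $P=Ke_N$, with $K=K(L)$ so large that $B_2(P)\subset E_t^+$ for $t\in[-T,0]$. Let $\psi$ be given by Lemma~\ref{conv} with $r_1=1$, $r_2=K+3$; thus $\psi\ge c$ in $B_2$. Take $R=R(L)$ large, with $\operatorname{supp}\psi\subset B_{R-3}$. Then take $M$ larger than the corresponding $R'$ of Lemma~\ref{hopf}.

\subsubsection{\textit{A Gain at a Fixed Time}}\label{gain}
Let $\xi\in\mathcal K$ satisfy
\begin{equation}\label{dir}
h\le|\xi'|\le5h,\qquad(\bar b(t)-b)\cdot\xi'\le\tfrac78\om|\xi'| .
\end{equation}
\emph{We claim that at time $t$, \eqref{mono} holds for $x\in B_R$ with $g=c\om h$.}

The reflection $x\to-x$ exchanges the phases, so we consider only $H^+$, and omit $t$. By monotonicity we may take $\xi\in\partial\mathcal K$. Choose an integer $j$ such that, for $\Xi=j\xi$, the length $|\Xi'|$ is a small fixed constant, up to a factor $2$. By \eqref{coarse},
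\[
\int\big(f(x'+\Xi')-f(x')\big)\zeta\,dx'=\bar b\cdot\Xi'+O(\om|\Xi'|^2)\le\Xi_N-c\om .
\]
So $f(x_1'+\Xi')\le f(x_1')+\Xi_N-c\om$ at some $x_1\in\Gamma_t$ with $|x_1'|\le1$. Using \eqref{coarse} again, we find $c_2>0$ such that
\[
x+\tilde\xi\in E_t^+\qquad\text{if }x\in E_t^+\cap B_{2c_2}(x_1),\quad|\tilde\xi-\Xi|\le c_2\om .
\]
Let $\psi_1$ be given by Lemma~\ref{conv} with center $P_1=x_1-\frac14c_2e_N$, with $r_2=\frac12c_2$, and with $r_1$ such that $B_{2r_1}(P_1)\subset E_t^-$. Let $\bar B_{\eps_1}(\tau_1)\subset\mathcal K$ have $\Xi$ on its boundary, where $\eps_1$ is a small multiple of $\om$. Put
\[
v(y)=\max\{H^+(x):|x-y|\le\eps_1(1+c\psi_1(y))\}.
\]
Then $v=0$ on $\bar B_{r_1}(P_1)$, and $H^+(\cdot+\tau_1)$ is $p$--harmonic in $B_{r_2}(P_1)\cap\{v>0\}$. By hypothesis, $H^+(\cdot+\tau_1)\ge e^{-T\om}v$ on $\partial B_{r_2}(P_1)$. By comparison this holds in the whole ball. Take $y=x_1+\frac18c_2e_N$ and $x_2=y+\tau_1-\Xi$. For small $T$, \eqref{grad} gives
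\[
H^+(x_2+\Xi)\ge e^{-T\om}H^+(x_2+c\eps_1e_N)\ge e^{c\om}H^+(x_2).
\]
Hence $H^+(x+\xi)\ge e^{c\om h}H^+(x)$ at one of the points $x=x_2+i\xi$, $0\le i<j$. All these points satisfy $d(x)\ge d(x_2)\ge c$. Now apply Lemma~\ref{hopf} to $V=e^{5T\om h}H^+(\cdot+\xi)$ and $W=H^+$. For small $T$ this proves the claim.

\subsubsection{\textit{The Displacement of a Flat Piece}}
In the next lemma $\ka$ and $\ell$ may be changed by bounded factors.

\begin{lemma}\label{move}
Let $x_o\in\Gamma_{t_{i+1}}\cap B_R$, $|\nu|=1$, and $s=\nu\cdot(x-x_o)$. Suppose that $A^\pm>0$ and that, for $t\in[t_i,t_{i+1}]$, we have $a^\pm A^\pm\le\gm$ and
\[
H^+\le A^+(s+\ka\ell)_+,\qquad H^-\ge A^-(s+\ka\ell)_-\qquad\text{in }B_\ell(x_o).
\]
Set $W(t)=(a^+A^+)^{p-1}-(a^-A^-)^{p-1}$. Then for every $\varrho\ge\ell/\ka$
\[
\dist(x_o-\varrho\nu,E_{t_i}^+)\le\varrho+\int_{t_i}^{t_{i+1}}W\,dt+\gm\ka\Delta .
\]
The same statement holds with the phases exchanged.
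\end{lemma}
\pf Let $x_o=0$. Put $\varsigma(t)=\ka\Delta+\int_t^{t_{i+1}}(W+\gm_*\ka)$, $Z=Z_{\varsigma(t)}$, and $G=Z_-$. It suffices to show that $G(\cdot,t_i)>0$ somewhere in $E_{t_i}^+\cap B_\ell$, for then $\dist(-\mathsf R\nu,E^+_{t_i})<\mathsf R+\varsigma(t_i)$. Suppose this is false.

Let $\tilde A^\pm=(1\pm\gm\ka)A^\pm$, and consider
\[
G^+=(H^+/\tilde A^+-Z)_+\ \text{ in }E_t^+\cap B_\ell,\qquad G^-=(-H^-/\tilde A^--Z)_+\ \text{ in }E_t^-\cap B_\ell .
\]
Both have trace $G$ on $\Gamma_t$. By \eqref{shell} they vanish for $|x|\ge\ell/2$, and so does $G$ in $E_t^+$. Set $\mathcal E(t)=\int_{E_t^+\cap B_\ell\cap\{G>0\}}|DZ|^p$. By the monotonicity of $\ba$, and since $Z$ is $p$--harmonic in $B_\ell$,
\begin{align*}
k_t^+(G)&=-\int_{E_t^+}\ba(DH^+)\cdot DG^+\le-(\tilde A^+)^{p-1}\int_{E_t^+}\ba(DZ)\cdot DG^+=(\tilde A^+)^{p-1}\mathcal E,\\
k_t^-(G)&=-\int_{E_t^-}\ba(DH^-)\cdot DG^-\ge(\tilde A^-)^{p-1}\int_{E_t^-}\ba(DZ)\cdot DG^-=(\tilde A^-)^{p-1}\mathcal E,
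\end{align*}
where everything is restricted to $B_\ell$. On $\{G>0\}$ we have $G_t=-(W+\gm_*\ka)(1+O(\ka))$ and $|DZ|=1+O(\ka)$. Use (A3) with $G$ times a cutoff equal to $1$ in $B_{\ell/2}$, and recall that $\frac d{dt}\int\chi G=\int\chi G_t-\int f_tG\,dx'$. For large $\gm_*$ we find that $\int_{B_\ell}\chi G\,dx$ at time $t_{i+1}$ does not exceed the error term of (A3).

On the other hand, $G(\cdot,t_{i+1})\ge\ka\Delta/2$ in $B_{\ka\Delta/4}$, so this integral is at least $c(\ka\Delta)^{N+1}$. This is a contradiction once the error is a sufficiently high power of $\dl$. This requirement fixes $\eta_1$.\bbox

\subsubsection{\textit{A Family of Inclusions}}
Let $\bar b$ be the mean of $\bar b(t_i)$ over the times $t_i<-T/2$. Fix $\xi_o\in\partial\mathcal K$ with
\begin{equation}\label{good}
2h\le|\xi_o'|\le4h,\qquad(\bar b-b)\cdot\xi_o'\le\tfrac12\om|\xi_o'| .
\end{equation}
Put $\iota_i=1$ if $(\bar b(t_i)-b)\cdot\xi_o'\le\frac34\om|\xi_o'|$, and $\iota_i=0$ otherwise. Since $|\bar b(t_i)-b|\le\gm\om$, we have $\iota_i=1$ for a fixed fraction of the times $t_i<-T/2$.

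Let $\bar B_{2\eps}(\tau)\subset\mathcal K$ have $\xi_o$ on its boundary. Here $\eps=ch$, with $c$ so small that the points of this ball have $h\le|\xi'|\le5h$, and satisfy \eqref{dir} at $t_i$ whenever $\iota_i=1$. For small $h_o$ we have $\eps\ge\dl$. Define
\begin{gather*}
d_0(y,t)=\dist(y,E_t^++\tau),\qquad d_1(y,t)=\dist(y,E_t^-),\\
\vp_i=\eps+\eps\om\Delta\sum_{j<i}(c_3\iota_j\psi-\gm_3T).
\end{gather*}
The constants $c_3\le1$ and $\gm_3$ are chosen below, independently of $T$. Note that $|D\vp_i|\le\gm\eps\om T$. We shall prove by induction that
\begin{equation}\label{Pi}
y\in B_{R-1},\quad d_1(y,t_i)\le\eps\quad\Longrightarrow\quad d_0(y,t_i)\ge\vp_i(y).
\end{equation}
Since $\bar B_{2\eps}(\tau)\subset\mathcal K$, this implication holds at every time with $\eps$ in place of $\vp_i$. In particular it holds for $i=0$.

We record two consequences of \eqref{Pi}. First, for $y\in B_{R-2}$ and $s=d_1(y,t_i)-\eps\le\eps$,
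\begin{equation}\label{Pi2}
\vp_i(y)\le d_0(y,t_i)+s+|s|\,\|D\vp_i\|_\infty .
\end{equation}
Indeed, apply \eqref{Pi} after moving $y$ a distance $|s|$ towards its nearest point of $\overline{E^-_{t_i}}$ if $s\ge0$, or of $\overline{E^+_{t_i}}+\tau$ if $s<0$.

Second, at time $t_i$, for $y\in B_{R-2}$, $|z-y|\le\eps$ and $|x-y|\le\vp_i(y)$,
\begin{equation}\label{static}
H^+(z)\ge e^{g_i}H^+(x-\tau),\quad H^-(x-\tau)\ge e^{g_i}H^-(z),\qquad g_i=\eps\om(c\iota_i-\gm T).
\end{equation}
Where $\psi(y)=0$, this follows from the hypothesis and \S~\ref{gain}. For $y\in\bar B_1(P)$ it follows in the same way, because $\vp_i\le\eps+\eps\om T$, while $|D\log H^+|\le\gm$ and $H^-=0$ near that ball. In the remaining annulus, fix $e=z-y$. Let $v^+(y)$ and $v^-(y)$ be the maximum of $H^+(\cdot-\tau)$ and the minimum of $H^-(\cdot-\tau)$ over $\bar B_{\vp_i(y)}(y)$. By \eqref{Pi}, $H^+(\cdot+e)$ is $p$--harmonic where $v^+>0$. By \eqref{Pi2}, $v^->0$ where $H^-(\cdot+e)>0$. Lemma~\ref{conv} and the comparison principle give \eqref{static}.

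\subsubsection{\textit{The Induction Step}}
Assume \eqref{Pi} at $t_i$, and suppose that it fails at $t_{i+1}$ for some $y$. Then $\vp_{i+1}(y)>\eps$, so $y\in\operatorname{supp}\psi$. By \eqref{Pi2}, at both times
\[
d_1(y,\cdot)=\eps+O(\bar\ell^2),\qquad d_0(y,\cdot)=\vp_i(y)+O(\bar\ell^2).
\]
Let $x_o\in\Gamma_{t_{i+1}}+\tau$ and $z_o\in\Gamma_{t_{i+1}}$ be nearest points to $y$. Define $\lambda>0$ and unit vectors $\nu_0,\nu_1,\nu$ by
\[
\nu_0=\frac{x_o-y}{|x_o-y|},\qquad\nu_1=\frac{y-z_o}{|y-z_o|},\qquad\lambda\nu=\nu_0+D\vp_i(y).
\]
The function $|x_o-\cdot|-\vp_i$ is at least $-\bar\ell^2$ on $\bar B_{\eps-\bar\ell^2}(z_o)$, by \eqref{Pi}. At $y$ it is $O(\bar\ell^2)$ and has gradient $-\lambda\nu$, and its Hessian is $O(1/\eps)$ nearby. Evaluating it at $y+c\eps(\nu-\nu_1)-\gm\bar\ell^2\nu_1$, we find $\eps|\nu-\nu_1|^2\le\gm\bar\ell^2$.

Choose a rotation $O$ with $O\nu=\nu_0$. For $|z-z_o|\le\bar\ell$ set
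\[
Y(z)=x_o+\lambda O(z-z_o)-\gm(\bar\ell^2/\eps)\nu_0,\qquad\tilde y=y+z-z_o,\qquad s=\nu\cdot(z-z_o).
\]
Then $|z-\tilde y|\le\eps$. The component of $Y(z)-\tilde y$ along $\nu_0$ equals $|x_o-y|+D\vp_i(y)\cdot(z-z_o)-\gm\bar\ell^2/\eps$, and its other components are $O(\bar\ell)$. Hence $|Y(z)-\tilde y|\le\vp_i(\tilde y)$ if $\gm$ is large. By \eqref{static}, at time $t_i$,
\[
e^{g_i}H^+(Y(z)-\tau)\le H^+(z),\qquad H^-(z)\le e^{-g_i}H^-(Y(z)-\tau).
\]
Since $Y$ is a similarity, these four functions are $p$--harmonic where positive.

Put $\sig_*^+=\sig^+(z_o',t_i,\eps)$ and $\sig_*^-=\sig^-(x_o'-\tau',t_i,\eps)$. Taking $x=y=z$ in \eqref{static} shows that
\[
\sig^+(x_o'-\tau',t_i,\eps)\le\gm\sig_*^+,\qquad\sig^-(z_o',t_i,\eps)\le\gm\sig_*^- .
\]
The balls about $y$ with radii $d_0(y,t_i)$ and $d_1(y,t_i)$ lie in $E^-_{t_i}+\tau$ and $E^+_{t_i}$ respectively. Moreover $\bar\ell^2/\eps\le\dl\ka\ell$. Therefore \eqref{balls} verifies the hypotheses of Lemma~\ref{sandwich} for the first pair of functions, with $A=\sig_*^+$. It also does so for the second pair, with $A=\sig_*^-$ and $-s$ in place of $s$. We obtain $A^\pm\approx\sig_*^\pm$ such that, in $B_\ell(z_o)$,
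\begin{align*}
H^+(Y(z)-\tau)&\le e^{-g_i}A^+(s+\gm\ka\ell)_+,&H^+(z)&\ge A^+(s-\gm\ka\ell)_+,\\
H^-(Y(z)-\tau)&\ge e^{g_i}A^-(s+\gm\ka\ell)_-,&H^-(z)&\le A^-(s-\gm\ka\ell)_- .
\end{align*}
By (A1), these bounds persist in a slightly smaller ball for all $t\in[t_i,t_{i+1}]$. We may also replace $\nu$ by $\nu_1$ in the two bounds on the right. By (A2), the functions $w^\pm=(a^\pm A^\pm)^{p-1}$ satisfy $w^++w^-\approx1$ on this interval.

Now apply Lemma~\ref{move} at $x_o-\tau$ with normal $\nu_0$. Apply it also at $z_o$ with normal $-\nu_1$ and the phases exchanged. With integrals over $[t_i,t_{i+1}]$, we get
\begin{align*}
d_0(y,t_i)&\le d_0(y,t_{i+1})+\textstyle\int W_0+\gm\ka\Delta,&W_0&=\lambda^{1-p}\big(e^{-(p-1)g_i}w^+-e^{(p-1)g_i}w^-\big),\\
d_1(y,t_i)&\le\eps-\textstyle\int W_1+\gm\ka\Delta,&W_1&=w^+-w^- .
\end{align*}
Since $|\lambda-1|\le\gm\eps\om T$, we have $W_1-W_0\ge\eps\om(c\iota_i-\gm T)$. The right-hand side of \eqref{Pi2} is increasing in $s$, and $\ka\le\eps\om T$ for small $\dl$. Therefore
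\[
\vp_i(y)\le d_0(y,t_{i+1})-\eps\om\Delta(c\iota_i-\gm T).
\]
We take $c_3\le c$ and $\gm_3=\gm$, with these values of $c,\gm$. Then $\vp_{i+1}(y)\le d_0(y,t_{i+1})$, contrary to our assumption. This proves \eqref{Pi} for all $i$.

\subsubsection{\textit{End of the Proof of Lemma~\ref{step}}}
For $t_i\ge-T/2$ we have $\vp_i\ge\eps+\eps\om(cT-\gm_3T^2)$ in $B_2$. Fix $T$ so small that $\gm_3T\le c/2$. By \eqref{static} and (A1), there is $c_4>0$ such that \eqref{mono} holds with
\[
\xi=\xi_o-c_4\om|\xi_o'|e_N,\qquad g=-\gm\om h,\qquad x\in B_1,\quad t\in[-T/2,0].
\]
This is true for every $\xi_o\in\partial\mathcal K$ satisfying \eqref{good}. Set $b'=b+2c_1(\bar b-b)$ and $\om'=(1-c_1)\om$, with $c_1\ll c_4$. For a unit vector $e$,
\[
b'\cdot e+\om'\ge\begin{cases}b\cdot e+(1-c_4)\om&\text{if }(\bar b-b)\cdot e\le\om/2,\\ b\cdot e+\om&\text{otherwise.}\end{cases}
\]
By monotonicity in $x_N$, \eqref{mono} therefore holds with $g=-\gm\om|\xi'|$ for all $\xi$ in the new cone with $2h\le|\xi'|\le4h$. Longer vectors are handled by subdivision. Finally choose $\vartheta\le1/(2M)$ with $\gm\om\le T\om'/\vartheta$.\bbox

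\section{Proofs of the Theorems~\ref{T1}--\ref{T2}}
\subsection{Persistence of the Slope}

\begin{lemma}\label{persist}
There are $\Lambda_o,\eps_o>0$, depending only on $N,p,L$, such that the following holds for small $r$. Let $Q=B_r'(x_o')\times(t_o-r^\mu,t_o]$, where either
\begin{description}
\item[(i)] $\mu=1$ and $S(X,r)\ge\Lambda_o$ in $Q$, or
\item[(ii)] $\mu=\frac12$ and $S(X,\rho)\ge\rho^{\eta_1}$ for $X\in Q$, $\rho\le r$.
\end{description}
Assume that $\be(X,\rho)\le\eps_o$ whenever $X\in Q$, $\rho\le r$, and $S(X,\rho)\ge S(X,r)/\Lambda_o$. Then
\begin{equation}\label{comp}
\Lambda_o^{-1}S(X,r)\le S(X,\rho)\le\Lambda_oS(X,r)
\end{equation}
for all $\rho\le r$ and $X\in B'_{r/2}(x_o')\times(t_o-\frac12r^\mu,t_o]$.
\end{lemma}
\pf Let $Q_j$ have the same vertex as $Q$, with radius and height multiplied by $\frac12(1+2^{-j/4})$. We show by induction on $j$ that \eqref{comp} holds for $X\in Q_j$ and $2^{-j}r\le\rho\le r$. This is trivial for $j=0$. Assume it up to $j$, and take $X\in Q_{j+1}$ and $0\le i\le j$. Put
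\[
k=\lfloor\min\{\eta_1i/10,\ j-i\}\rfloor,\qquad\varrho=2^{k-i}r,\qquad q=2^{-k}\ge\varrho^{\eta_1}.
\]
We apply Theorem~\ref{decay} at $X$, with radius $\varrho$. Its time interval has length at most $\varrho^\mu$. If $i$ exceeds an absolute constant, the corresponding cylinder lies in $Q_{i+k}$, because $2^{(k-i)/2}\ll2^{-(i+k)/4}$. In $Q_{i+k}$, \eqref{comp} is known down to the scale $q^2\varrho$. By \eqref{one}, the values of $S(\cdot,t,r)$ on $B_r'(x_o')$ are comparable to one another. So the theorem applies with $\Lambda=\gm\Lambda_o^2$. Enlarging $\gm_1$ to cover the first values of $i$, we obtain
\[
\be(X,2^{-i}r)\le\min\{\eps_o,\gm_12^{-\al_1k}\}.
\]
If $\eps_o$ is small in terms of $\Lambda_o$, the sum over $i\le j$ is at most $1$, whatever $j$ is. Lemma~\ref{dini} gives $\sig^\pm(X,\rho)\approx\sig^\pm(X,r)$ for $2^{-j-1}r\le\rho\le r$. By \eqref{chain},
\[
\gm^{-1}S(X,r)-Cr^\theta\le S(X,\rho)\le\gm S(X,r)+Cr^\theta,
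\]
with $\gm$ independent of $\Lambda_o$. Since $S(X,r)\ge r^{\eta_1}$, the choice $\Lambda_o=2\gm$ closes the induction.\bbox

\subsection{Large Slopes}

\begin{lemma}\label{large}
There is $K\ge3$, depending on $u$, such that $S(X,r)\ge K$ implies $\be(X,r)\le\eps_o$ and $S^\pm(X,r)\ge\frac13S(X,r)$.
\end{lemma}
\pf Suppose the conclusion fails along a sequence with $S(X,r)\to\infty$. Then $r\to0$. Let $U$ be as in Theorem~\ref{approx}, and let $\psi_r=\psi((\cdot-x_o)/r)$ with $\psi\in C_o^1(\rr^N)$. Testing \eqref{eq} with $\psi_r$ over a time interval of length $r^{2-\theta}$ gives
\[
\Big|\int\ba(DU)\cdot D\psi_r\,dx\Big|\le C(\psi)\,r^{N-1}.
\]
Along a subsequence, the functions $U(x_o+r\,\cdot)/(rS)$ converge locally uniformly to some $V$, and the rescaled interfaces converge to a Lipschitz graph. The gradients converge off this graph and are bounded in $L^p_{\rm loc}$. Since $S\to\infty$, the function $V$ is $p$--harmonic in $\rr^N$.

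We have $V(0)=0$ and $V(e_N)-V(-e_N)=1$. By the strong maximum principle, both $V_+$ and $V_-$ are non-trivial, and so they belong to the classes $\mathcal H$ of the two sides. Consequently every level set $\{V=l\}$ is a graph with Lipschitz constant at most $L$. Apply \eqref{grad} to $V-l$ at the points $x$ and $0$, and let $l\to-\infty$. This gives $|DV(x)|\le\gm|DV(0)|$. By the interior $C^{1,\al}$ estimate, $V$ is linear. Thus $\be\to0$ and $S^\pm/S\to\frac12$, a contradiction.\bbox

By Theorem~\ref{approx}, assumption \eqref{nd} gives $S(X,r)\ge1/C$ for small $r$.

\begin{lemma}\label{stable}
Assume \eqref{nd}. If $h$ is small and $S(x',t_o,h)\ge K$, then $S(x',t,h)\ge S(x',t_o,h)/C$ for $|t-t_o|\le h$.
\end{lemma}
\pf We omit $x'$. Let $R\in[h,h^{1/2}]$ be maximal such that $S(t_o,\cdot)\ge K$ on $[h,R]$. We claim that $S(t,R)\ge S(t_o,R)/C$. If $R<h^{1/2}$, this holds because $S(t_o,R)=K$ and $S(t,R)\ge1/C$. If $R=h^{1/2}$, it follows from Lemma~\ref{time} and \eqref{almost}.

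Choose a sign with $S^\pm(t,R)\ge\frac12S(t,R)$, and drop it from $a^\pm,\sig^\pm$. Let $\rho\in[h,R]$. By Lemma~\ref{large}, $S^\pm(t_o,\rho)\ge1$. So \eqref{one} shows that $a(t_o,\cdot)$ changes by a factor $1+O(\rho^\theta)$ between $\rho$ and $\max\{\rho/2,h\}$. Hence $a(t_o,\rho)\approx a_o:=a(t_o,R)$. By \eqref{Ht},
\[
\sig(t,\rho)\approx\sig(t_o,\rho)\approx S(t_o,\rho)/a_o .
\]
In particular $a(t,R)\ge a_o/C$, and \eqref{chain} gives $|a(t,h)-a(t,R)|\le CR^\theta a_o$. Therefore $S(t,h)\ge a(t,h)\sig(t,h)\ge S(t_o,h)/C$.\bbox

\subsection{Proof of Theorem~\ref{T1}}
\subsubsection{\textit{The Slopes are Bounded}}
If $r$ is small and $S(X_o,r)$ exceeds a large constant $K'$, then Lemma~\ref{stable} and \eqref{one} give $S(\cdot,r)\ge\Lambda_oK$ in $B_r'(x_o')\times(t_o-r,t_o]$. By Lemmas~\ref{large} and \ref{persist}(i), $S(X_o,\rho)\le\Lambda_oS(X_o,r)$ for all $\rho\le r$. Fix a small $r_1$, and apply this to the largest $r\le r_1$ with $S(X_o,r)\ge K'$, if there is one. Either $r=r_1$ or $S(X_o,r)=K'$. We conclude that
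\[
1/C\le S(X,\rho)\le C\qquad\text{for all small $\rho$ and all $X$ near the origin.}
\]

\subsubsection{\textit{Proof of} (a)}
From here on $\al$ may depend on $u$. Theorem~\ref{decay} with $q=r^{\eta_1}$ gives $\be(X,\rho)\le C\rho^\al$. Thus $f(\cdot,t)\in C^{1,\al}$, uniformly in $t$. By \cite{Li}, a $p$--harmonic function vanishing on a $C^{1,\al}$ portion of the boundary has a H\"older continuous gradient up to that portion. This applies to $H^\pm(\cdot,t)$, uniformly in $t$. By Lemma~\ref{dini}, $1/C\le\sig^\pm\le C$. By \eqref{chain}, $a^\pm(X,r)$ converges at the rate $r^\theta$ as $r\to0$. So for each $(x_o,t_o)\in\Gamma$, Theorem~\ref{approx} provides bounded vectors $Du^\pm$ such that
\[
|u(x,t_o)-Du^\pm\cdot(x-x_o)|\le C|x-x_o|^{1+\al}\qquad\text{in }E_{t_o}^\pm .
\]
Take two points of $\Gamma$ at distance $\varrho$. Compare their expansions on a ball of radius $c\varrho^{1/4}$ inside the phase, using Lemma~\ref{time}. This shows that $Du^\pm$ are H\"older continuous on $\Gamma$, and the same argument applies to $D'f$. Interpolating the expansion with \eqref{int} gives $|Du(x,t)-Du^\pm(x',t)|\le Cd^\al$, for a smaller $\al$. Hence $Du$ is H\"older continuous up to $\Gamma$ from each side. Integration by parts in \eqref{eq} now yields \eqref{stefan} almost everywhere. Thus $f_t$ is H\"older continuous, and \eqref{stefan} holds everywhere.

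\subsubsection{\textit{A Hopf Principle}}
Suppose $u<0$ in $E^-$. We claim that $Du^-\ne0$ at the origin. If not, then $Du^+\neq0$ by \eqref{nd}, and so $f_t<0$ near the origin. By Whitney's extension theorem there is $\varrho\in C^{1,\al}$ which agrees with $f-x_N$ to first order on $\Gamma$, is smooth in $E^-$, and satisfies $|D^2\varrho|\le C\varrho^{\al-1}$ there. Set
\[
Z=\eps(\varrho+\varrho^{1+\al/2}-|x|^2-t^2).
\]
Then $Z_t<0<\Delta_pZ$ in $E^-\cap\mathcal N$, for a ball $\mathcal N$ about the origin independent of $\eps$. For small $\eps$ we have $Z\le-u$ on the boundary of this set, hence inside. This forces $Du^-\ne0$ at the origin, a contradiction. The positive phase is treated in the same way.

\subsubsection{\textit{Proof of} (b)}
We use the partial hodograph transform, as in \cite{Ko}. In each phase where $u\not\equiv0$, we now have $\partial_Nu\ge1/C$ near the origin, and $u$ is smooth in the interior. Define $\phi$ by $u(x',\phi(x',z,t),t)=z$. Here $z$ varies in a neighbourhood of $0$, which is one-sided if only one phase is present. Write $D\phi=(D'\phi,\phi_z)$. Then $\phi$ and $D\phi$ are H\"older continuous on each side of $\{z=0\}$.

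For $w=(w',w_N)$ with $w_N>0$, let
\[
\xi(w)=\frac{(-w',1)}{w_N},\qquad P(w)v=(w_Nv',\,v_N-w'\cdot v'),\qquad\bA(w)=-P(w)\,\ba(\xi(w)).
\]
The equation in the phases becomes $\phi_t=\dvg\bA(D\phi)$, and \eqref{stefan} says that $f_t$ is the jump of $\bA_N(D\phi)$ at $z=0$. Together they read
\begin{equation}\label{hod}
\phi_t\,\mu=\dvg\bA(D\phi),\qquad\mu=dz+\dl_{\{z=0\}},
\end{equation}
where $dz$ and the flux are omitted on the side of an absent phase. Since $D\xi(w)v=-w_N^{-2}P^Tv$ and $(DP(w)v)\ba\perp v$, we have
\[
D\bA(w)v\cdot v=w_N^{-2}D\ba(\xi)P^Tv\cdot P^Tv\ge|v|^2/C
\]
on compact subsets of $\{w_N>0\}$.

Let $\mathcal X^s$ be the local version of $L^2(dz;H^s(\rr^N_{x',t}))$, and take $\al\le\frac14$. We have $\phi,D\phi\in\mathcal X^{\al/2}$. Suppose $\phi,D\phi\in\mathcal X^s$, so that also $\bA(D\phi)\in\mathcal X^s$. For a cutoff $\zeta$, the function $v=\zeta\phi$ satisfies
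\[
v_t\,\mu=\dvg(\zeta\bA(D\phi))-D\zeta\cdot\bA(D\phi)+\zeta_t\phi\,\mu .
\]
Take the Fourier transform in $(x',t)$, with dual variables $(\xi',\tau)$. The trace inequality bounds $(1+|\xi'|)\|\hat v\|^2_{L^2(\mu)}$ by $C(\|\hat v\|^2_{L^2}+\|\widehat{Dv}\|_{L^2}^2)$. Testing with $\bar{\hat v}$ and taking imaginary parts bounds $|\tau|\|\hat v\|^2_{L^2(\mu)}$ by products of transforms of functions in $\mathcal X^s$. Hence $\zeta\phi\in L^2(\mu;H^{s+1/2})$ for every cutoff $\zeta$.

Let $\Delta_j$ be the Littlewood--Paley projections in $(x',t)$. Extend $D\phi$ off a neighbourhood of $\operatorname{supp}\zeta$ to a function $w$, by convex interpolation with a constant of $\{w_N>0\}$. We use Bony's paralinearization theorem and the standard commutator estimate \cite[Chapter~2]{BCD}. For $w-\text{const}\in H^s\cap C^\al$ and smooth $\bA$, they give
\[
\|\Delta_j(\zeta\bA(w))-D\bA(w)\Delta_j(\zeta w)\|_{L^2}\le C2^{-j(s+\al)}(1+\|w-\text{const}\|_{H^s}),
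\]
with $C$ depending on $\|w\|_{C^\al}$. We apply this for each $z$. Now apply $\Delta_j$ to the equation for $v$, and test with $\Delta_jv$. The time derivative drops out, and ellipticity gives
\[
\|D\Delta_jv\|_{L^2}^2\le C2^{-j(s+\al)}\|D\Delta_jv\|_{L^2}+C2^{-j(2s+1/2)}.
\]
Thus $\phi,D\phi\in\mathcal X^{s+\al/2}$, and by induction they belong to every $\mathcal X^s$.

On each side, $\partial_z\bA_N=\phi_t-\dvg'\bA'$. Since $\partial\bA_N/\partial w_N>0$, $\phi_z$ is a smooth function of $\bA_N$ and $D'\phi$. These two facts give all derivatives in $z$, by induction. So $\phi$ is smooth up to $\{z=0\}$ from each side, and $f=\phi|_{z=0}$ is smooth.\bbox

\subsection{Proof of Theorem~\ref{T2}}
Take all constants for $L=1$, set $\eta_o=\eta_1/4$, and let $L_o\le\eps_o$ be small. Since $\be\le L_o$ everywhere, Lemma~\ref{dini} gives
\begin{equation}\label{power}
c(\rho/R)^{\gm L_o}\le\frac{\sig^\pm(X,\rho)}{\sig^\pm(X,R)}\le\gm(R/\rho)^{\gm L_o}\qquad\text{for }\rho\le R .
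\end{equation}
By \eqref{growth} and Theorem~\ref{approx}, there are arbitrarily small $R$ with $S(0,0,R)>R^{\eta_1/2}$. Fix one of them; the inequality persists for $X$ near the origin. For such $X$ and all small $\rho$, \eqref{chain} and \eqref{power} yield
\[
S(X,\rho)\ge c(\rho/R)^{\gm L_o}(R^{\eta_1/2}-CR^\theta)\ge\rho^{\eta_1}.
\]
Apply Lemma~\ref{persist}(ii) with $x_o'=0$, $t_o=\frac14r^{1/2}$ and $r$ small. It gives $S(X,\rho)\ge r^{\eta_1}/\Lambda_o$ for all $\rho\le r$ and all $X$ near the origin. This is \eqref{nd}.

Finally, let $p\le2$ and, say, $u>0$ in $E^+$. Let $\tilde H$ and $\tilde d$ be the functions $H^+$ and $d$ associated with $\tilde f=f+\min\{|x'|^2+t^2,L_o^2/4\}$. Set $Z=\eps\tilde H^{1+\eta_o/2}$, with $\eps\le1$. If $L_o$ is small, \eqref{power} for $\tilde f$ gives $\eps\tilde d^{1+\eta_o}/C\le Z\le C\tilde d$ above the graph of $\tilde f$, near the origin. By \eqref{grad}, \eqref{Ht} and $p\le2$,
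\[
|Z_t|\le CZ/\tilde d,\qquad\Delta_pZ\ge cZ^{p-1}/\tilde d^{\,p}\ge Z/(C\tilde d^{\,2}).
\]
So $Z$ is a subsolution where it is positive, in a ball about the origin independent of $\eps$. On the boundary of this ball, the support of $Z$ is a compact subset of $E^+$. For small $\eps$, comparison gives $u\ge Z$, and \eqref{growth} follows.\bbox

\end{document}
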